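\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\cl}{\overline}
\newcommand{\on}{\operatorname}
\renewcommand{\phi}{\varphi}

\title[Double covers of curves and Enriques surfaces]{Enriques surfaces over $\cl{\F}_p$ are versal for \'etale double covers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be an Enriques surface over $\cl{\F}_p$, $p$ odd, with a non-isotrivial elliptic pencil. We prove that every \'etale double cover of every smooth projective curve $C$ is the pull-back of the K3 cover of $S$ by a morphism $C\to S$. Thus the torsion classes on $C\times S$ which violate the integral Hodge conjecture over the complex numbers are all accounted for, over $\cl{\F}_p$, by graphs of morphisms. The proof is unconditional, and applies to cyclic covers of any degree prime to $p$ and elliptic surfaces with two multiple fibres. We deduce the strong integral Tate conjecture for $1$-cycles on $C\times S$ over every finite field containing a suitable one. We also deduce that the converse theorem of Graber, Harris, Mazur and Starr fails over $\cl{\F}_p$.
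\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a finite field of odd characteristic $p$, let $k=\cl{\F}$, and let $\ell\neq p$ be a prime. For a smooth projective geometrically connected threefold $X$ over $\F$, the strong integral Tate conjecture for $1$-cycles predicts that the cycle map
\begin{equation}\label{strong}
CH^2(X)\otimes\Z_\ell\to H^4(X,\Z_\ell(2))
\end{equation}
is onto. Its geometric form predicts that the image of
\begin{equation}\label{geom}
CH^2(X_k)\otimes\Z_\ell\to H^4(X_k,\Z_\ell(2))
\end{equation}
contains every class with open stabilizer. Schoen \cite{S1} deduced the geometric form from the Tate conjecture for all surfaces over finite fields. Colliot-Th\'el\`ene and Kahn \cite{CTK} related both forms to the group $H^3_{\rm nr}(-,\Q_\ell/\Z_\ell(2))$. Recent unconditional results concern separably rationally connected fibrations over a curve (Tian and Xu \cite{TX}) and the cube of the Fermat cubic (Scavia and Suzuki \cite{SS}).

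A basic test case is the product $X=C\times S$ of a curve and an Enriques surface. A $1$-cycle on $X_k$ is a correspondence from $C_k$ to $S_k$, and it pulls the canonical class $\omega_S$ back to an element of $\on{Pic}(C_k)[2]$. For $\ell=2$, the map \eqref{geom} is onto exactly when every element arises in this way. Benoist and Ottem \cite{BO} showed that this can fail over $\mathbb C$. Colliot-Th\'el\`ene and Scavia \cite{CTS} proved that \eqref{strong} is onto if the Tate conjecture holds for surfaces and the Jacobian of $C$ has no $\F$-point of order $2$. Scavia \cite{Sc} removed the first hypothesis. The second one is destroyed by a finite extension of $\F$, so these results say nothing unconditional about \eqref{geom}.

We prove that the required correspondences exist, and that one can take them to be \emph{morphisms}.

\begin{thm}\label{enriques}
Let $S$ be an Enriques surface over $k$ having an elliptic pencil with non-constant $j$-invariant. For every smooth projective connected curve $C$ over $k$ and every $\eta\in\on{Pic}(C)[2]$, there is a non-constant morphism $f\colon C\to S$ with $f^*\omega_S\simeq\eta$.
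\end{thm}

In other words, every unramified quadratic twist over $k(C)$ of the K3 cover of $S$ has a rational point. The integral Tate conjecture only asks for a zero-cycle of odd degree. The hypothesis on $S$ holds as soon as some elliptic pencil has a nodal fibre.

Theorem \ref{enriques} is a special case of a statement in which the Kodaira dimension may be $1$ and the geometric genus is arbitrary. Let $\pi\colon S\to\P^1$ be a relatively minimal elliptic surface over $k$ with no multiple fibre outside $0$ and $\infty$. Write $\pi^*(0)=m_0F_0$ and $\pi^*(\infty)=m_\infty F_\infty$, where $m_0,m_\infty\geq1$ are the multiplicities. Set
\[e=\gcd(m_0,m_\infty),\qquad L=\mc O_S\bigl((m_0/e)F_0-(m_\infty/e)F_\infty\bigr)\in\on{Pic}(S)[e].\]

\begin{thm}\label{elliptic}
Suppose that the generic fibre of $\pi$ has non-constant $j$-invariant and has a divisor of degree prime to $p$. For every smooth projective connected curve $C$ over $k$ and every $\eta\in\on{Pic}(C)[e]$, there is a morphism $f\colon C\to S$ such that $\pi\circ f$ is non-constant and $f^*L\simeq\eta$.
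\end{thm}

Returning to $1$-cycles, we obtain the following, with no conjecture and no condition on the Jacobian.

\begin{thm}\label{cycles}
Let $S$ be an Enriques surface over $\F$ such that $S_k$ has an elliptic pencil with non-constant $j$-invariant. Let $C$ be a smooth projective geometrically connected curve over $\F$, and let $X=C\times S$.

(a) For all $\ell\neq p$, the map \eqref{geom} is onto and $H^3_{\rm nr}(k(X),\Q_\ell/\Z_\ell(2))=0$.

(b) There is a finite extension $\F_0/\F$ such that, for every finite extension $\F'/\F_0$ and all $\ell\neq p$, the map \eqref{strong} for $X_{\F'}$ is onto and $H^3_{\rm nr}(\F'(X),\Q_\ell/\Z_\ell(2))=0$.
\end{thm}

The next consequence uses rational points and not only zero-cycles. Graber, Harris, Mazur and Starr \cite{GHMS} proved that a proper morphism of complex varieties with a section over every smooth curve in the base has a \emph{pseudo-section}. This means that its generic fibre contains a geometrically irreducible, geometrically rationally connected closed subvariety.

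\begin{thm}\label{ghms}
Over $k$ there is a smooth projective family of K3 surfaces $\mc X\to M$, with $M$ smooth and projective, which has no pseudo-section, but whose pull-back along every morphism from a smooth projective curve to $M$ has a section.
\end{thm}

Here are the ingredients of the proof of Theorem \ref{elliptic}. It is easy to find maps $\phi\colon C\to\P^1$ whose lifts to $S$, if they exist, induce $\eta$. The obstruction to lifting $\phi$ lies in a Tate--Shafarevich group, and we vary $\phi$ until it vanishes. This is the strategy of \cite{CSS} for pencils of genus one curves. To kill the obstruction we use Schoen's idea \cite{S1,S2}. An element of an odd special orthogonal group has a fixed vector, and if the monodromy is large, Chebotarev's theorem lets one choose the direction of the vector fixed by Frobenius. Schoen then needs the Tate conjecture to make this vector algebraic.

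For elliptic surfaces the Tate conjecture is known in analytic rank one. This does not apply directly: for a general Enriques surface the Jacobian pencil already has rank $8$, and the forced vector raises the analytic rank to $9$. We get around this as follows. In \S\ref{lifting} we present $C$ as a cover of a line with group $\mathfrak S_d$, and we move the obstruction to the twist of the elliptic curve by the standard representation $\rho_1$. The sum of $\rho_1$ and $\rho_2=\Lambda^2\rho_1$ is induced from a quadratic character and does not contain the trivial representation. So the two twists together come from a single auxiliary elliptic curve, which does not see the old points. In \S\ref{monodromy} we construct a family in which the cohomology attached to $\rho_1$ has odd dimension, that attached to $\rho_2$ has even dimension, and both have large monodromy. The last point is proved by Katz's method of moments \cite{K}. In \S\ref{points} we find a member for which the auxiliary curve has analytic rank one and its point of infinite order kills the obstruction. Theorems \ref{cycles} and \ref{ghms} are proved in \S\ref{applications}, which ends with a remark on what is left open.

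That K3 surfaces over $\cl{\F}_p$ can carry far more curves than dimension counts predict was discovered by Bogomolov and Tschinkel \cite{BT}, for rational curves on Kummer surfaces and by a different method.

\subsection*{Notation and known results}
If $T$ is a variety over $k(t)$ and $\phi$ is a non-constant element of a field $F\supset k$, then $T_\phi$ is the $F$-variety obtained through $t\mapsto\phi$. For an elliptic curve $E$ and a lattice $\mc L$ with finite Galois action, $E\otimes\mc L$ is the usual twist of a power of $E$; its Tate module is $T_\ell E\otimes\mc L$. Frobenius means geometric Frobenius.

If $\mc A$ is an abelian variety over $F=k(\!(z)\!)$, the N\'eron model shows that $\mc A(F)$ has an $\ell$-divisible subgroup of finite index. Hence
\begin{equation}\label{localinj}
H^1(F,\mc A[\ell^\infty])\hookrightarrow H^1(F,\mc A),
\end{equation}
and the Kummer map $\mc A(F)\to H^1(F,V_\ell\mc A)$ is zero.

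We use the results of \cite{D} freely. In particular, the geometric monodromy of an elliptic curve with non-constant $j$-invariant is open in $\on{SL}_2(\Z_\ell)$ \cite[3.5.5]{D}. We also use two further theorems.

(Q) \emph{An elliptic curve over a global function field whose $L$-function has a simple zero at $1$ has a point of infinite order.} This is due to Qiu \cite{Q}, after work of Ulmer \cite{U} and of Yun and Zhang \cite{YZ}.

(GT) \emph{Let $W$ be a non-degenerate quadratic space of dimension at least $5$ over an algebraically closed field of characteristic $0$. Let $H\subset\on O(W)$ be a closed subgroup with $H^\circ$ reductive. If $(W^{\otimes8})^H$ has dimension $105$, which is the value for $\on O(W)$, then $H\supset\on{SO}(W)$.} This is due to Guralnick and Tiep \cite[Theorem 1.4]{GT}.

\section{Lifting the obstruction}\label{lifting}

Sections \ref{lifting} to \ref{points} are devoted to the following statement.

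\begin{thm}\label{main}
Let $T$ be a smooth projective curve of genus one over $k(t)$ whose Jacobian $E$ has non-constant $j$-invariant. Let $m,n\geq1$ be prime to $p$. Suppose that $n$ kills the class $\xi\in H^1(k(t),E)$ of $T$, and that
\begin{equation}\label{loc}
T\text{ has points over }k(\!(t^{1/m})\!),\ k(\!(t^{-1/m})\!)\text{ and }k(\!(t-a)\!)\text{ for all }a\in k^*.
\end{equation}
Let $C$ be a smooth projective connected curve over $k$, let $K=k(C)$, and let $g\in K^*$ have divisor divisible by $m$. Then there is a non-constant $\phi\in gK^{*m}$ such that $T_\phi(K)\neq\emptyset$.
\end{thm}

Since the units of $k[\![z]\!]$ are $m$-th powers, \eqref{loc} is equivalent to:
\begin{equation}\label{loc2}
T_\phi(k(\!(z)\!))\neq\emptyset\text{ for every non-constant }\phi\in k(\!(z)\!)\text{ with }m\mid\on{ord}_z\phi.
\end{equation}

We make three normalizations. Let $r$ be the largest divisor of $m$ such that $g=g_1^r$ for some $g_1\in K$. By \eqref{loc2} the triple $(T_{t^r},g_1,m/r)$ satisfies the hypotheses, and the theorem for it implies the theorem for $(T,g,m)$. So we assume that \emph{$g$ is not an $r$-th power for any divisor $r>1$ of $m$}. Replacing $(t,g)$ by $(1/t,1/g)$ if necessary, we assume that \emph{$j(E)$ has a pole $t_1\neq\infty$}. Replacing $n$ by $2n$, we assume that $n>1$.

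\subsection{A cover with symmetric monodromy}

\begin{lemma}\label{cover}
There is $s\in gK^{*m}$ defining a separable map $C\to\P^1$ of degree $d=m\delta$, with $4n\mid\delta$, such that:

(i) every point above $0$ or $\infty$ has ramification index $m$;

(ii) there are at least two branch points in $k^*$, and the inertia at each of them is generated by a transposition;

(iii) the Galois closure of $K/k(s)$ has group $\mathfrak S_d$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the genus of $C$ and write $\on{div}g=mD_0$. Let $D$ be a reduced effective divisor whose degree $\delta\geq2\gamma+3$ is divisible by $4n$. The space $H^0(C,\mc O(D+D_0))$ surjects onto the sections over any subscheme of length at most $4$. Take a general element $y$ of it, seen in $K$, and put $s=gy^m$. Then $\on{div}s=m(Z-D)$, with $Z$ reduced and disjoint from $D$. This gives the degree, separability and (i).

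Near a point $x\notin D$ we have $s=\tilde y^m$, where $\tilde y=g^{1/m}y\in\hat{\mc O}_x$ depends linearly on $y$. Outside $D\cup Z$, a ramification index at least $3$ at a given point imposes two independent conditions on $y$. Ramification at two given points, with equal values of $s$, imposes three. So for general $y$ every fibre above $k^*$ has at least $d-1$ points. By the Hurwitz formula there are $2\gamma-2+2\delta$ branch points in $k^*$. This gives (ii).

Let $k(s)\subset K'\subsetneq K$. If $K'/k(s)$ ramified above some $a\in k^*$, the fibre of $s$ above $a$ would have at most $d-[K:K']\leq d-2$ points. So $K'/k(s)$ ramifies only above $0$ and $\infty$, with indices dividing $m$. By Abhyankar's lemma $K'\subset k(s^{1/m})$, so $K'=k(s^{1/r})$ with $r\mid m$. Then $g$ is an $r$-th power, and $r=1$. Thus the Galois group is primitive. It contains a transposition, so it is $\mathfrak S_d$.
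\end{proof}

Fix such an $s$ and put $K_0=k(s)$. The Galois group of $K_0$ acts on $\Z^d$ through $\mathfrak S_d$. Let $\mc L\subset\Z^d$ be the lattice of vectors with sum zero. The representations $\rho_1=\mc L\otimes\Q$ and $\rho_2=\Lambda^2\rho_1$ are orthogonal and absolutely irreducible, of dimension at least $3$. For a non-zero polynomial $P\in k[s]$ put
\[\phi=sP(s)^m,\qquad \mc A_1=E_\phi\otimes\mc L,\qquad \mc A_2=E_\phi\otimes\Lambda^2\mc L.\]
Here $E_\phi$ and the $\mc A_i$ are taken over $K_0$. As an element of $K$, the function $\phi$ is non-constant and belongs to $gK^{*m}$. There is an exact sequence
\begin{equation}\label{trace}
0\to\mc A_1\to\on{Res}_{K/K_0}E_\phi\to E_\phi\to0.
\end{equation}

Lift $\xi$ to $\alpha\in H^1(k(t),E[n])$. As $n\mid d$, the vector $(1,\dots,1)\in(\Z/n)^d$ is an invariant element of $\mc L/n$. It defines an embedding $E_\phi[n]\to\mc A_1[n]$. Let
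\[\alpha_P\in H^1(K_0,\mc A_1[n]),\qquad\xi_P\in H^1(K_0,\mc A_1)\]
be the images of $\alpha$. The image of $\xi_P$ in $H^1(K_0,\on{Res}_{K/K_0}E_\phi)=H^1(K,E_\phi)$ is the class of $T_\phi$. \emph{It therefore suffices to find $P$ with $\xi_P=0$.}

\subsection{The obstruction comes from parabolic cohomology}

\begin{lemma}\label{localtriv}
The class $\xi_P$ vanishes over the completion $F$ of $K_0$ at any point $v\in\P^1(k)$.
\end{lemma}

\begin{proof}
Suppose $v\in k^*$. Then $C$ has an unramified point above $v$, so \eqref{trace} splits over $F$. Hence $H^1(F,\mc A_1)$ injects into $\bigoplus_{w\mid v}H^1(K_w,E_\phi)$, where the image of $\xi_P$ vanishes by \eqref{loc2}.

Suppose $v\in\{0,\infty\}$. Then $K\otimes F=(F')^\delta$ with $F'/F$ cyclic of degree $m$. So $\Z^d=R^\delta$ as a Galois module, where $R=\Z[\on{Gal}(F'/F)]$. Consider the equivariant map
\[R\to\mc L,\qquad y\mapsto((1-\delta)y,y,\dots,y).\]
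Since $n\mid\delta$, it sends the norm element to $(1,\dots,1)$ modulo $n$. So over $F$ our embedding $E_\phi[n]\to\mc A_1[n]$ is induced by a composite
\[E_\phi\to\on{Res}_{F'/F}E_\phi\to\mc A_1,\]
whose first arrow is the canonical one. This arrow kills the class of $T_\phi$, because $T_\phi(F')\neq\emptyset$ by \eqref{loc2}.
\end{proof}

Fix a finite set $\Sigma\subset\P^1(k)$, containing $0$ and $\infty$, outside which $E$ has good reduction and $\alpha$ is unramified. Let $U_P\subset\P^1$ be the complement of $\phi^{-1}(\Sigma)$ and of the branch points of $s$. For $i=1,2$ put
\[W_{i,\ell}(P)=\on{Im}\bigl[H^1_c(U_P,V_\ell\mc A_i)\to H^1(U_P,V_\ell\mc A_i)\bigr]=H^1(\P^1,j_*V_\ell\mc A_i),\]
where $j\colon U_P\to\P^1$ is the inclusion. The Weil pairing and cup-product give a non-degenerate symmetric form on $W_{i,\ell}(P)$, with values in $\Q_\ell$. Since $V_\ell E$ is irreducible under every open subgroup of the geometric Galois group, $V_\ell\mc A_i$ has no geometric invariants or coinvariants.

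For $\ell\mid n$, let $\alpha_{P,\ell}\in H^1(U_P,\mc A_1[\ell^\infty])$ be the image of the $\ell$-primary part of $\alpha_P$. Let $\Omega_\ell(P)$ be the set of vectors of $W_{1,\ell}(P)$ which map to $\alpha_{P,\ell}$.

\begin{prop}\label{coset}
Suppose that $\phi(a)\notin\Sigma$ for some branch point $a\in k^*$ of $s$. Then $\Omega_\ell(P)$ is a non-empty open subset of $W_{1,\ell}(P)$.
\end{prop}

\begin{proof}
If non-empty, it is a coset of a lattice. By Lemma \ref{localtriv} and \eqref{localinj}, the class $\alpha_{P,\ell}$ vanishes over the completions at all points outside $U_P$. So it comes from $H^1_c(U_P,\mc A_1[\ell^\infty])$. It is enough to show that $H^2_c(U_P,T_\ell\mc A_1)=0$, for then $H^1_c(U_P,V_\ell\mc A_1)$ surjects onto that group.

Up to a twist, $H^2_c(U_P,T_\ell\mc A_1)$ is the module of coinvariants of $T_\ell E_\phi\otimes\mc L$. The conjugates of the inertia group at $a$ act trivially on $T_\ell E_\phi$, and they act on $\mc L$ through all the transpositions $\tau_{ij}$. For distinct $h,i,j$ we have $(1-\tau_{ij})(e_i-e_h)=e_i-e_j$, and these vectors generate $\mc L$. So the coinvariants vanish.
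\end{proof}

\section{Parity and monodromy}\label{monodromy}

\subsection{Choice of a family}

For $t\in\Sigma\setminus\{\infty\}$, let $\Delta_t\subset\G_m\times\A^1$ be the reduced curve $\{sx^m=t\}$. These curves are pairwise disjoint and \'etale over $\G_m$. If the graph of $P$ meets $\Delta_t$ with contact $c\geq1$ above $v\in k^*$, then $\phi(v)=t$. The ramification index of $\phi$ at $v$ is $c$ if $t\neq0$, and $mc$ if $t=0$.

Choose a branch point $s_1\in k^*$ of $s$, a point $s_2\in k^*$ which is not a branch point, and a multiple $N\geq20$ of $p$. Let $(c_1,c_2)\in\{0,1\}\times\{0,2\}$. Choose a residue class modulo $(s-s_1)^3(s-s_2)^3$ whose members have the following property for $\nu=1,2$: above $s_\nu$, the graph has contact exactly $c_\nu$ with $\Delta_{t_1}$ and meets no other $\Delta_t$. Let $\A(c_1,c_2)$ be the affine space of polynomials of degree at most $N$ in this class.

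The values and derivatives of $P$ at a point other than $s_1,s_2$ can be prescribed freely. So a general $P\in\A(c_1,c_2)$ satisfies:
\begin{itemize}
\item[(G1)] $\deg P=N$ and $P(0)\neq0$;
\item[(G2)] $\phi(a)\notin\Sigma$ for every branch point $a\in k^*\setminus\{s_1\}$ of $s$;
\item[(G3)] above $k^*\setminus\{s_1,s_2\}$, the graph of $P$ is transversal to all the $\Delta_t$.
\end{itemize}

\begin{prop}\label{parity}
One can choose $(c_1,c_2)$ so that, for all $P\in\A(c_1,c_2)$ satisfying {\rm(G1)--(G3)}, the dimension of $W_{1,\ell}(P)$ is odd, that of $W_{2,\ell}(P)$ is even, and both are at least $5$.
\end{prop}

\begin{proof}
Let $\rho=\rho_i$. By the Grothendieck--Ogg--Shafarevich formula,
\[\dim W_{i,\ell}(P)=\sum_{v\in\P^1(k)}a_v-4\dim\rho,\]
where $a_v$ is the Artin conductor of $V_\ell E_\phi\otimes\rho$ at $v$; it does not depend on $\ell$.

The representation $\rho$ is tame, and $\phi$ is tame at every point of $\phi^{-1}(\Sigma)$: its indices at $0$ and $\infty$ are $1$ and $1+mN$. So $a_v$ depends only on $\phi(v)$, on the ramification index of $\phi$ at $v$, and on the local monodromy of $\rho$. The total contact of the graph with $\Delta_t$ is $1+mN$ if $t\neq0$, and $N$ if $t=0$. It follows that the dimension depends only on $(c_1,c_2)$. When $(c_1,c_2)$ changes, only three things change: $a_{s_1}$, $a_{s_2}$, and the number of intersections with $\Delta_{t_1}$ above the other points.

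The curve $E$ is potentially multiplicative at $t_1$, and $p$ is odd. So at a point of contact $c\geq1$ with $\Delta_{t_1}$, the inertia group $I$ acts on $V_\ell E_\phi$ by $\varepsilon^c$ times a non-trivial unipotent representation. Here $\varepsilon$ is either always trivial or always the quadratic character of $I$. At such a point
\begin{equation}\label{cond}
a_v=2\dim\rho-\dim(\rho\otimes\varepsilon^c)^I\geq\dim\rho.
\end{equation}
There are at least $N-3$ such points, so the dimension is at least $(N-7)\dim\rho\geq5$.

Let $b(\rho)$ be the dimension of the $(-1)$-eigenspace of a transposition. We compute modulo $2$.

Pass from $c_1=0$ to $c_1=1$. This removes $a_{s_1}=2b(\rho)\equiv0$ and one transversal intersection. If $\varepsilon=1$, that intersection contributed $\dim\rho$, and the new $a_{s_1}$ is $\dim\rho+b(\rho)$. If $\varepsilon\neq1$, it contributed $0$, and the new $a_{s_1}$ is $b(\rho)$. In both cases the dimension changes by $b(\rho)$.

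Pass from $c_2=0$ to $c_2=2$. This replaces two equal contributions by $a_{s_2}=\dim\rho$. So the dimension changes by $\dim\rho$.

Finally, since $4\mid d$,
\[(b(\rho_1),b(\rho_2))=(1,d-2)\equiv(1,0),\qquad(\dim\rho_1,\dim\rho_2)=\Bigl(d-1,\tbinom{d-1}2\Bigr)\equiv(1,1).\]
Hence all four pairs of parities occur.
\end{proof}

Fix this choice and write $\A=\A(c_1,c_2)$. Choose a finite field $\F_q\subset k$, containing the $m$-th roots of unity, over which $E$, $\alpha$, $\Sigma$, $C$, $s$, $s_1$, $s_2$ and $\A$ are defined. By generic base change there is a dense open $B\subset\A$, over $\F_q$, on which (G1)--(G3) hold and on which, for all $\ell\mid n$, the groups
\[H^1_c(U_P,T_\ell\mc A_i),\qquad H^1(U_P,T_\ell\mc A_i),\qquad H^1(U_P,\mc A_1[n])\]
are the stalks of the corresponding direct images, and these are lisse. The $W_{i,\ell}(P)$ then form lisse orthogonal sheaves $W_{i,\ell}$ on $B$, pure of weight $0$.

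\subsection{The eighth moment}

\begin{prop}\label{big}
For $i=1,2$ and $\ell\mid n$, the image of $\pi_1(B_k)$ in $\on O(W_{i,\ell})$ is open for the $\ell$-adic topology.
\end{prop}

\begin{proof}
Write $W=W_{i,\ell}$ and $\rho=\rho_i$. Let $Q$ be a power of $q$; implied constants do not depend on $Q$. For $t\in\F_Q\setminus\Sigma$ put $a(t)=Q+1-\#E_t(\F_Q)$, and put $a(t)=0$ for $t\in\Sigma$. Let $Y\subset\F_Q^*$ be the complement of $s_2$ and of the branch points. For $v\in Y$, let $r(v)$ be the trace of Frobenius at $v$ on $\rho$. For $P\in\A(\F_Q)$ set
\[\sigma(P)=\sum_{v\in Y}X_v(P),\qquad X_v(P)=r(v)\,a\bigl(vP(v)^m\bigr).\]
The group $H^2_c(U_P,V_\ell\mc A_i)$ vanishes. The group $H^1_c(U_P,V_\ell\mc A_i)$ has bounded dimension and weights $\leq0$, and its part of weight $0$ is $W_{i,\ell}(P)$. So the trace formula gives $\sigma(P)=O(Q)$ for all $P\in\A(\F_Q)$, and
\begin{equation}\label{tr}
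\on{Tr}(\on{Frob}_P\mid W)=-\sigma(P)/Q+O(Q^{-1/2})\qquad\text{for }P\in B(\F_Q).
\end{equation}

Take $P$ uniformly at random in $\A(\F_Q)$. Its values at any eight points of $Y$ are independent and uniform. So the $X_v$ are $8$-wise independent, and they are $O(Q^{1/2})$. For any function $h$ on $\F_Q^*$,
\[\sum_{x\in\F_Q^*}h(vx^m)=\sum_{\chi^m=1}\chi(v)^{-1}\sum_{t\in\F_Q^*}\chi(t)h(t).\]
Let $\chi^m=1$. Because $E$ has open monodromy in $\on{SL}_2$, Deligne's estimates give
\[\sum_t\chi(t)a(t)=O(Q),\qquad\sum_t\chi(t)a(t)^2=\mathbf 1_{\chi=1}\,Q^2+O(Q^{3/2}).\]
Because $\rho$ is geometrically irreducible of dimension greater than $1$, they also give
\[\sum_v\chi(v)^{-1}r(v)=O(Q^{1/2}),\qquad\sum_vr(v)^2=Q+O(Q^{1/2}).\]
It follows that
\[\mathbf E X_v=O(1),\qquad\sum_v\mathbf E X_v=O(Q^{1/2}),\qquad\sum_v\on{Var}X_v=Q^2+O(Q^{3/2}).\]

Expand the eighth power of $\sum_v(X_v-\mathbf EX_v)$. A term in which some index occurs exactly once has expectation zero. The terms with at most three distinct indices contribute $O(Q^7)$. The remaining terms correspond to the $105$ pairings of eight objects, and contribute $105(\sum_v\on{Var}X_v)^4+O(Q^7)$. Hence $\mathbf E(\sigma/Q)^8\to105$ as $Q\to\infty$.

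As $\sigma/Q$ is bounded, the complement of $B$ does not affect this limit. By \eqref{tr}, the mean of $\on{Tr}(\on{Frob}_P\mid W^{\otimes8})$ over $B(\F_Q)$ tends to $105$. Up to $o(1)$, this mean is the trace of the Frobenius of $\F_Q$ on the geometric coinvariants of $W^{\otimes8}$. The eigenvalues there have absolute value $1$, so the upper limit of the trace is the dimension. Thus the coinvariants have dimension $105$.

The geometric monodromy group of a pure sheaf has semisimple identity component. So (GT) shows that it contains $\on{SO}(W)$. The Lie algebra of the $\ell$-adic image is then a non-zero ideal of the simple Lie algebra $\mathfrak{so}(W)$, and the image is open.
\end{proof}

\section{A point of infinite order, and proof of Theorems \ref{enriques} and \ref{elliptic}}\label{points}

\begin{prop}\label{frob}
There are a finite extension $\F'/\F_q$ and a point $P\in B(\F')$ such that, for every prime $\ell\mid n$, the Frobenius of $\F'$ has the following properties:

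(i) $1$ is a simple root of its characteristic polynomial on $W_{1,\ell}(P)$, and the fixed line meets $\Omega_\ell(P)$;

(ii) $1$ is not an eigenvalue on $W_{2,\ell}(P)$.
\end{prop}

\begin{proof}
We work with the stalks at a fixed point of $B(k)$. The curves $U_P$ are affine, so
\[H^1(U_P,\mc A_1[\ell^\infty])=H^1(U_P,T_\ell\mc A_1)\otimes\Q_\ell/\Z_\ell.\]
The classes $\alpha_P$ are the restrictions of one class on the total space of the family $(U_P)$ over $\F_q$. Hence the sets $\Omega_\ell(P)$ are preserved by transport along paths in $B$. They are non-empty and open, by (G2), Lemma \ref{cover}(ii) and Proposition \ref{coset}.

Let $\Gamma$ be the image of $\pi_1(B)$ in $\prod_{\ell\mid n}\on O(W_{1,\ell})\times\on O(W_{2,\ell})$. In each factor choose a pro-$\ell$ open subgroup of $\on{SO}(W_{1,\ell})\times\on{SO}(W_{2,\ell})$, and intersect $\Gamma$ with the product of these. As the primes are distinct, the intersection is a product $\prod_\ell H_\ell$. It is open in $\Gamma$. By Proposition \ref{big}, $H_\ell$ has open image in both $\on{SO}(W_{1,\ell})$ and $\on{SO}(W_{2,\ell})$.

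Let $O_\ell\subset H_\ell$ be the set of elements satisfying (i). Since $\dim W_{1,\ell}$ is odd, every element of $\on{SO}(W_{1,\ell})$ has the eigenvalue $1$. Simplicity of this root is an open condition, and where it holds the fixed line varies continuously. So $O_\ell$ is open.

It is also non-empty. Choose a non-isotropic $w\in\Omega_\ell$. The space $w^\perp$ is an orthogonal sum of non-degenerate planes. So there is $u\in\mathfrak{so}(W_{1,\ell})$ which kills $w$ and is invertible on $w^\perp$. For large $r$, the element $\exp(\ell^ru)$ satisfies (i) and lies in the image of $H_\ell$.

Thus $O_\ell$ contains a coset of an open subgroup of $H_\ell$, and its image in $\on{SO}(W_{2,\ell})$ is Zariski dense. The function $\det(1-h)$ is not identically zero on $\on{SO}(W_{2,\ell})$, because this group contains $-1$, the dimension being even. So the elements of $O_\ell$ satisfying (ii) form a non-empty open set $O'_\ell$. By Chebotarev's theorem, $\prod_\ell O'_\ell$ contains a Frobenius element of a closed point of $B$.
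\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\F'$ and $P$ as in Proposition \ref{frob}. The Galois closure of $\F'(C)/\F'(s)$ has group $\mathfrak S_d$ and constant field $\F'$. Let $K_1$ be the fixed field of $\mathfrak S_2\times\mathfrak S_{d-2}$, and let $\chi$ be the sign character of the factor $\mathfrak S_2$. Let $E'$ be the quadratic twist of $E_\phi$ over $K_1$ by $\chi$. We have
\[\on{Ind}_{\mathfrak S_2\times\mathfrak S_{d-2}}^{\mathfrak S_d}\chi=\Lambda^2(\Q^d)=\rho_1\oplus\rho_2.\]
So $\on{Res}_{K_1/\F'(s)}E'$ is isogenous to $\mc A_1\times\mc A_2$, and
\[L(E',z)=\det\bigl(1-|\F'|^{1-z}\on{Frob}\mid W_{1,\ell}(P)\oplus W_{2,\ell}(P)\bigr).\]
This has a simple zero at $z=1$. By (Q), $\mc A_1\times\mc A_2$ has a point of infinite order over $\F'(s)$.

The groups $\mc A_i(K_0)$ are finitely generated, by the Lang--N\'eron theorem. So the Kummer maps $\mc A_i(K_0)\otimes\Q_\ell\to H^1(U_P,V_\ell\mc A_i)$ are injective. They commute with Frobenius. Their images lie in $W_{i,\ell}(P)$, since the local Kummer maps are zero. By (ii), $\mc A_2(\F'(s))$ is finite. Hence $\mc A_1(\F'(s))$ contains a point of infinite order. By (i), for each $\ell\mid n$ the line spanned by its Kummer class meets $\Omega_\ell(P)$.

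Therefore $\alpha_{P,\ell}$ is in the image of $\mc A_1(K_0)\otimes\Q_\ell/\Z_\ell$, and so it maps to zero in $H^1(K_0,\mc A_1)$. These images are the primary components of $\xi_P$. Thus $\xi_P=0$, and $T_\phi(K)\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{elliptic}]
Let $T$ be the generic fibre of $\pi$, and let $n$ be the degree of a divisor on $T$, chosen positive and prime to $p$. Then $n$ kills the class of $T$, and $m_0$ and $m_\infty$ divide $n$. Put $m=m_0m_\infty$.

A fibre of multiplicity $\mu$ is $\mu$ times a curve of Kodaira type, and such a curve has a reduced component. A formal arc transversal to that component has ramification index $\mu$ over $\P^1$. This proves \eqref{loc}.

The group $\on{Pic}^0(C)$ is divisible, so there is a divisor $D_0$ with $\mc O_C((m/e)D_0)\simeq\eta$. Then $mD_0=\on{div}g$ for some $g\in K^*$. Theorem \ref{main} gives a non-constant $\phi=gx^m$ and a morphism $f\colon C\to S$ with $\pi\circ f=\phi$. The bundle $L$ is defined by the divisor $\frac1e\on{div}(t)$. So $f^*L$ is defined by $\frac1e\on{div}\phi=\frac me(D_0+\on{div}x)$, and $f^*L\simeq\eta$.
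\end{proof}

\begin{proof}[Proof of Theorem \ref{enriques}]
An elliptic pencil on $S$ has exactly two multiple fibres $2F_0$ and $2F_\infty$. We have $\omega_S\simeq\mc O_S(F_0-F_\infty)$, and the generic fibre has a divisor of degree $2$; see \cite[Chapter V]{CD}. Apply Theorem \ref{elliptic}.
\end{proof}

\section{One-cycles, pseudo-sections, and proof of Theorems \ref{cycles} and \ref{ghms}}\label{applications}

We recall the theorem of Kahn and of Colliot-Th\'el\`ene and Kahn \cite[Th\'eor\`eme 2.2]{CTK}. For a smooth projective variety over $\F$ or $k$, the torsion of the cokernel of the $\ell$-adic cycle map on $CH^2$ is isomorphic to the quotient of $H^3_{\rm nr}(-,\Q_\ell/\Z_\ell(2))$ by its maximal divisible subgroup. For $X=C\times S$ with $S$ an Enriques surface, zero-cycles are geometrically supported on a curve. So $H^3_{\rm nr}(k(X),\Q_\ell/\Z_\ell(2))$ has finite exponent, and \eqref{strong} has finite cokernel \cite[Propositions 3.2 and 3.23]{CTK}.

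\begin{proof}[Proof of Theorem \ref{cycles}]
(a) By the K\"unneth formula,
\[H^4(X_k,\Z_\ell(2))=H^4(S_k,\Z_\ell(2))\oplus H^2(S_k,\Z_\ell(1))\oplus\bigl(H^1(C_k,\Z_\ell)\otimes H^3(S_k,\Z_\ell(2))\bigr).\]
The first two summands are algebraic, and the third is zero for odd $\ell$. Let $\ell=2$. Then $H^3(S_k,\Z_2(2))=H^3(S_k,\Z/2)$ is dual to $H^1(S_k,\Z/2)$, a group of order $2$ generated by the class $\omega$ of the K3 cover. So the map
\[H^4(X_k,\Z_2(2))\to H^1(C_k,\Z/2),\qquad z\mapsto\on{pr}_{C*}(z\cup\on{pr}_S^*\omega)\]
vanishes on the first two summands and is bijective on the third. It sends the graph of $f\colon C_k\to S_k$ to $f^*\omega$. By Theorem \ref{enriques}, \eqref{geom} is onto. Then $H^3_{\rm nr}(k(X),\Q_\ell/\Z_\ell(2))$ is divisible and of finite exponent, hence zero.

(b) Let $A_0$ denote the Chow group of zero-cycles of degree zero. For $S$ it is a torsion group over every field. By \cite[Th\'eor\`eme 4.4]{CTS}, the group $A_0(S_{k(C)})\{\ell\}$ embeds in $\on{Hom}(\on{Pic}(S_k)\{\ell\},\on{Pic}^0(C_k))$. So it is finite for $\ell=2$ and zero otherwise. Choose $\F_0$ so that all its elements come from $\F_0(C)$.

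For $\F'\supset\F_0$, the map $A_0(S_{\F'(C)})\{\ell\}\to A_0(S_{k(C)})\{\ell\}$ is onto. By \cite[Th\'eor\`eme 3.6]{CTS}, this implies that
\[H^3_{\rm nr}(\F'(X),\Q_\ell/\Z_\ell(2))\to H^3_{\rm nr}(k(X),\Q_\ell/\Z_\ell(2))\]
is injective. By (a), the first group vanishes. The cokernel of \eqref{strong} for $X_{\F'}$ is then finite and torsion-free, hence zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ghms}]
Let $F(x,y)$ be a general linear combination of the monomials $x^iy^j$ with $0\leq i,j\leq4$ and $i+j$ even. The double cover $Z$ of $\P^1\times\P^1$ given by $w^2=F$ is a K3 surface. The involution $\iota(x,y,w)=(-x,-y,-w)$ acts freely, and $S=Z/\iota$ is an Enriques surface. The fibres $y=0$ and $y=\infty$ are given by independent even quartics. So they have different $j$-invariants, and Theorem \ref{enriques} applies to $S$.

The Hasse invariant of $Z$ is the coefficient of $(xy)^{p-1}$ in $F^{(p-1)/2}$. It is non-zero for $F=x^2y^2$, hence for general $F$. So $Z$ is ordinary, and in particular it is not uniruled.

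Let $\tilde M$ be a smooth complete intersection of dimension $5$ on which a linear involution acts freely (Serre's construction). Let $M$ be the quotient, and let $\eta\in H^1(M,\Z/2)$ be the class of $\tilde M$. By the weak Lefschetz theorem, $H^5(\Z/2,\Z/2)$ injects into $H^5(M,\Z/2)$. That is, $\eta^5\neq0$. Put
\[\mc X=(Z\times\tilde M)/(\Z/2)\to M.\]
Given $C\to M$, a morphism $C\to S$ which pulls $Z$ back to $C\times_M\tilde M$ yields a section of $\mc X\times_MC$. Such a morphism exists by Theorem \ref{enriques}.

Suppose that there is a pseudo-section. Over an algebraic closure of $k(M)$ it is a point or a rational curve $R$ on $Z$. In the second case $R$ is defined over $k$, since $Z$ is not uniruled. Invariance under the twisted Galois action then gives $\iota(R)=R$. But an automorphism of the normalization $\P^1$ of $R$ has a fixed point, whereas $\iota$ has none.

So $\mc X$ has a point over a finite purely inseparable extension $L'$ of $k(M)$. This gives an $L'$-point of $M\times S$. Let $M'$ be the normalization in $L'$ of its closure. The pull-backs of $\tilde M$ and of $Z$ to $M'$ agree generically, hence everywhere. Since $H^5(S,\Z/2)=0$, the class $\eta^5$ vanishes on $M'$. But $M'\to M$ is proper and generically finite of odd degree. By Poincar\'e duality on $M$, it is injective on cohomology with $\Z/2$-coefficients. This is a contradiction.
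\end{proof}

\begin{rmk}
We do not prove the integral Tate conjecture for $1$-cycles in general, and even for $C\times S$ two points are left open. First, Proposition \ref{frob} only uses Frobenius elements close to the identity. It therefore gives no control on the field of definition of $f$, and we do not show that one can take $\F_0=\F$ in Theorem \ref{cycles}(b). Second, Propositions \ref{parity} and \ref{big} both need a non-constant $j$-invariant. Enriques surfaces all of whose elliptic pencils are isotrivial, if there are any, are not covered.
\end{rmk}

\end{document}
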